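\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem*{comb}{Combination Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{defn}{Definition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\G{\Gamma}
\def\P{\mathcal P}\def\C{\mathcal C}\def\ssm{\smallsetminus}
\def\<{\langle}\def\>{\rangle}

\begin{document}
\title[Non-positive curvature for mapping tori]{Non-positive curvature for mapping tori of free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which mapping tori $F\rtimes_\phi\Z$ of automorphisms of finitely generated free groups are virtually CAT(0). The only obstruction comes from the Flat Torus Theorem, and it is always visible in a subgroup whose monodromy grows linearly.
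\end{abstract}
\maketitle

\section*{Introduction}

Each automorphism $\phi$ of a finitely generated free group $F$ determines a group $F\rtimes_\phi\Z$, its \emph{mapping torus}. Bridson and Groves \cite{BG} proved that all of these groups satisfy a quadratic isoperimetric inequality. The most geometric reason for a group to do so is that it is \emph{CAT(0)}: it acts geometrically (properly and cocompactly by isometries) on a proper CAT(0) space. Our purpose is to decide, up to finite index, when this reason applies.

It applies when $\phi$ is induced by a homeomorphism of a surface with boundary \cite{Leeb}, and when $F$ has rank two \cite{Brady}. Hagen and Wise \cite{HW} proved that it applies whenever $F\rtimes_\phi\Z$ is hyperbolic. Samuelson \cite{Sam}, Lyman \cite{Ly} and Delage \cite{De} found families of CAT(0) examples of polynomial growth.

On the other hand, Gersten \cite{Ge} showed that the mapping torus of $[a\mapsto a,\ b\mapsto ba,\ c\mapsto ca^2]$ is not CAT(0). Three elements of the coset $t\<a\>$ are conjugate, and no inner product on $\<a,t\>\cong\Z^2$ gives three collinear points the same norm. Delage points out that every known obstruction comes, like this one, from linear growth. We formalise such arguments as follows.

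\begin{defn}
A \emph{Euclidean structure} on a torsion-free group assigns a real number $(g|h)$ to each pair of commuting elements, invariantly under conjugation, so that
\begin{itemize}
\item on each abelian subgroup $A$ it extends to an inner product on $A\otimes\R$;
\item for each $g$, the map $h\mapsto(g|h)$ is a homomorphism on the centraliser of $g$.
\end{itemize}
\end{defn}

\begin{main}
For $G=F\rtimes_\phi\Z$, the following are equivalent.
\begin{enumerate}
\item $G$ has a CAT(0) subgroup of finite index.
\item $G$ acts properly by semisimple isometries on a complete CAT(0) space.
\item $G$ has a Euclidean structure.
\item Every subgroup $F'\rtimes\Z$ of $G$, with $F'\le F$ finitely generated and monodromy of at most linear growth, has a Euclidean structure.
\end{enumerate}
\end{main}

The proof reduces (4) to a finite condition, namely that a system of linear equations have a positive definite solution (Definition \ref{d:flat}). We do not determine when the passage to finite index in (1) can be avoided.

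The analogy with surface automorphisms suggests such a statement. A Haken 3-manifold with a hyperbolic piece is non-positively curved \cite{Leeb}, and for graph manifolds the question comes down to matching flat metrics on finitely many tori \cite{BK,KL}. Likewise $F\rtimes_\phi\Z$ is hyperbolic relative to the mapping tori of its maximal polynomially growing subgroups \cite{Gh,DL}, which we call its \emph{polynomial pieces}.

\begin{corA}\label{c:A}
$F\rtimes_\phi\Z$ is virtually CAT(0) if and only if each of its polynomial pieces is.
\end{corA}

The analogy does not supply a proof. In general there are no tori along which to separate the exponential part of $F\rtimes_\phi\Z$ from the polynomial pieces, and those pieces may be CAT(0) without being cocompactly cubulated \cite{MP}. We must therefore insert non-cubical geometry into a cube complex. The following theorem does this; it is not special to mapping tori. Piecewise flat spaces, defined in Section \ref{s:models}, include all piecewise Euclidean complexes.

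\begin{comb}
Let $G$ be a torsion-free group that is hyperbolic relative to residually finite subgroups and acts relatively geometrically on a CAT(0) cube complex. If each peripheral subgroup acts geometrically on a piecewise flat CAT(0) space, then $G$ is CAT(0).
\end{comb}

In Part 1 we treat automorphisms of polynomial growth. The key point is that translation lengths can be prescribed freely for elements that are hyperbolic in an acylindrical splitting. In Part 2 we prove the Combination Theorem. In Part 3 we construct the relative cubulation needed to apply it and deduce the Main Theorem.

\part{Automorphisms of Polynomial Growth}

This part is devoted to the following case of the implication $(4)\Rightarrow(1)$.

\begin{thmA}\label{t:B}
Let $P$ be the mapping torus of a polynomially growing automorphism. If $P$ satisfies {\rm(4)}, then a subgroup of finite index in $P$ acts geometrically on a piecewise flat CAT(0) space.
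\end{thmA}

\section{Models}\label{s:models}

We use three facts from \cite{BH} freely. Gluing CAT(0) spaces along closed convex subsets preserves the CAT(0) property (II.11.1). A complete, simply connected, locally CAT(0) length space is CAT(0) (II.4.1). The Euclidean cone on a CAT(1) space is CAT(0) (II.3.14).

A CAT(0) space with a geometric action is \emph{piecewise flat} if it is the union of an invariant, locally finite family of compact convex subsets, each isometric to a convex subset of a Euclidean space. This property passes to products, to closed convex subsets, and to spaces glued along such subsets.

A \emph{model} for a group $A$ is a geometric action of a finite-index subgroup of $A$ on a piecewise flat CAT(0) space. The \emph{length} of $g\in A$ in the model is $1/n$ times the translation length of any power $g^n$ that acts.

\begin{lemma}\label{l:sep}
Let $H\le F\rtimes\Z$ be a subgroup, not contained in $F$, with $H\cap F$ finitely generated. Then $H$ is separable. Consequently every finite-index subgroup of $H$ contains the intersection of $H$ with a finite-index normal subgroup of $F\rtimes\Z$.
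\end{lemma}

\begin{proof}
Let $F_n$ be the intersection of the subgroups of index at most $n$ in $F$. The subgroups $F_nH$ have finite index, and they intersect in $H$ by M.~Hall's theorem. The same applies to the finite-index subgroups of $H$.
\end{proof}

\section{Shortening Geodesics}

An action on a tree is \emph{acylindrical} if all sufficiently long segments have trivial stabiliser. The next lemma is a metric relative of Wise's omnipotence theorem \cite{Wi1}.

\begin{lemma}[Shortening Lemma]\label{l:short}
Let a torsion-free group $A$ act geometrically on a piecewise flat CAT(0) space $Y$. Suppose that $Y$ is a tree of spaces over an acylindrical $A$-tree $T$, made of convex vertex spaces joined by Euclidean collars $Y_e=\R^d\times[0,1]$, $d\ge0$. Suppose that the edge groups are separable in $A$.

Let $s_1,\dots,s_r$ be hyperbolic on $T$, with axes in distinct orbits, and let $\ell_i>0$. Then $A$ has a model in which every conjugate of $s_i$ has length $\ell_i$, and every element that is elliptic on $T$ has the same length as in $Y$.
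\end{lemma}

\begin{proof}
By an \emph{axis} we mean the axis in $T$ of a conjugate of some $s_i$. Its stabiliser is infinite cyclic. If the axes of two such conjugates have a long overlap, then their commutator fixes a long segment. So we may fix $M$ such that segments with $M$ edges have trivial stabiliser and distinct axes share fewer than $M$ edges.

\smallskip
\noindent\emph{Step 1: marking edges.} We find a finite-index subgroup $A'$ and an $A'$-invariant set of \emph{marked} edges such that each axis contains marked edges, with more than $2M$ edges between any two of them.

The axes make finitely many turns up to translation. By separability there is therefore a finite-index $A_1\le A$ such that every axis is immersed in $T/A_1$. Given $n\gg M$, let $T/A'$ be a finite covering graph of $T/A_1$ with girth greater than $4n$. Give its edges independent uniform labels in $[0,1]$, and mark an edge if its label is the least within distance $2M+1$.

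Consider the paths of length $n$ in the images of axes. The valence of $T/A'$ is bounded independently of $n$, and $O(n)$ of these paths pass through each edge. Hence there are constants $c,C>0$, independent of $n$, such that a given path has no marked edge with probability at most $e^{-cn}$, and this event is independent of the family of all but $Cn^2$ of the others. For large $n$ the Lov\'asz Local Lemma \cite{EL} provides the required marking.

\smallskip
\noindent\emph{Step 2: sharpening the edge spaces.} A \emph{gap} is a pair $e,e'$ of consecutive marked edges on an axis. For each gap, choose an edge $m$ between them with at least $M$ edges on either side, and a point $p$ in the open collar of $m$, called the \emph{tip}. The group $A'$ acts freely on the gaps with finitely many orbits. We make these choices equivariantly, with distinct gaps having distinct tips.

Fix a marked edge $e$. Let $D$ be the union of $e$ with the segments that run from $e$ up to, but not including, the edges $m$ of the gaps at $e$. Only one axis contains both $e$ and a given $m$, so these edges $m$ are distinct and lie outside $D$. Let $Y_D$ be the convex subspace of $Y$ over $D$.

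Let $N$ be a closed metric neighbourhood of $Y_e$ containing the tips of all gaps at $e$. It meets the near end of $Y_m$ in a convex set $B_m$, which is compact because the stabilisers of $e$ and $m$ intersect trivially. Define $K(e)$ to be the union of $N\cap Y_D$ with the Euclidean cones from the sets $B_m$ to their tips.

This set is convex. Indeed, a geodesic between two of its points stays in $N$, so it can enter or leave $Y_m$ only through $B_m$. The stabiliser of $e$ in $A'$ acts cocompactly on $K(e)$. We choose the sets $K(e)$ equivariantly.

Collapse the unmarked edges of $T$ to obtain a tree $T'$. For each vertex $v$ of $T'$, let $K(v)$ be a closed metric neighbourhood of the part of $Y$ over $v$. We use a single radius, so large that $K(v)$ contains $K(e)$ for each edge $e$ at $v$. Form a new tree of spaces $Z_0$ over $T'$, with vertex spaces $K(v)$ and collars $K(e)\times[0,L]$. It is CAT(0) and piecewise flat, and $A'$ acts on it geometrically.

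\smallskip
\noindent\emph{Step 3: excess angle.} Each axis determines a path in $Z_0$ that visits its tips in order, crossing each collar $K(e)\times[0,L]$ along the geodesic from one tip to the next. These paths meet the vertex spaces only at their own tips. Their angle with the $[0,L]$ direction is at most some $\eta$, which tends to $0$ as $L\to\infty$.

Near the tip $p$ of a gap $e,e'$, the space $K(v)$ is Euclidean, and $K(e),K(e')$ are convex cones meeting only at $p$. Thus their sets of directions at $p$ are at distance at least $\beta$, for some $\beta\in(0,1)$ independent of $p$ and $L$. Choose $L$ so that $\eta<\beta/4$.

The union of $K(v)$ with the two collars is, near $p$, the cone on a CAT(1) space $\Lambda$. Any path in $\Lambda$ joining the two directions of our path has length at least
\[2(\pi/2-\eta)+\beta>\pi+\beta/2 .\]
Join these two directions by a new arc of length $\theta\in(\pi-\beta/2,\pi)$. The result is still CAT(1), since a loop of length less than $2\pi$ lifts to the cover that unwraps the arc, and that cover is made of CAT(1) spaces glued at points. The parts of $\Lambda$ coming from $K(v)$ and from each collar remain $\pi$-convex, because a path that starts and ends in one of them and traverses the arc has length at least $\theta+\pi/2-\eta>\pi$.

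\smallskip
\noindent\emph{Step 4: attaching annuli.} Our paths project to finitely many closed polygons in $Z_0/A'$, each of length at least $L$. Erect a Euclidean isosceles triangle on each side of such a polygon, all with legs of the same length, and glue the triangles cyclically. If the legs are long, the angle $\theta$ of this cone at each tip lies in $(\pi-\beta/2,\pi)$. Delete a smaller homothetic cone about the apex. What remains is a flat annulus whose inner boundary is a local geodesic of any length we please below $L$.

Attach these annuli to $Z_0/A'$. This does not change the homotopy type. Away from the tips we are locally gluing half-planes along geodesics. At a tip, Step 3 applies, and any other collars present are glued along convex subsets of $K(v)$. So the resulting space is locally CAT(0). Its vertex spaces, collars and truncated triangles are locally convex. Hence its universal cover is piecewise flat and elliptic elements keep their lengths.

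The inner boundaries represent fixed powers of the conjugates of the $s_i$, one for each $A'$-orbit of axes. For large $L$ we can give them the required lengths.
\end{proof}

\section{Blocks and Towers}

Let $P$ be as in Theorem \ref{t:B}. We are free to replace the monodromy by a power. By \cite[Theorem 5.1.5]{BFH} it is then represented by a graph map that fixes the vertices and sends each edge $E_i$ to $E_iu_i$, where $u_i$ is a loop in the earlier edges.

Call the map $P\to\Z$ \emph{height}. The topological mapping torus is built from disjoint circles by attaching annuli, one at a time, along pairs of loops of height one. We shall reorder these annuli. All of the groups that arise are subgroups of $P$ whose elements of height zero form a finitely generated subgroup, so Lemma \ref{l:sep} applies to them.

\begin{definition}
A \emph{block} is a finite bipartite graph of groups, possibly disconnected, with two kinds of vertices. A \emph{Seifert} vertex $v$ has group $F_v\times\<t_v\>$, where $F_v$ is a finitely generated free group of height zero and the \emph{fibre} $t_v$ has height one. A \emph{flat} is a non-isolated vertex with group $E\cong\Z^2$. Each edge identifies some $E$ with a subgroup $\<w\>\times\<t_v\>$, where $\<w\>$ is maximal cyclic in $F_v$.

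We require that distinct edges at a Seifert vertex give non-conjugate subgroups $\<w\>$, and that distinct edges at a flat give distinct fibres in $E$.
\end{definition}

Each component of a block is the mapping torus of a Dehn twist automorphism, which grows at most linearly. Its Bass--Serre tree is acylindrical: two edge groups at a Seifert vertex meet only in the fibre, and two fibres in a flat generate subgroups with trivial intersection.

\begin{definition}
A \emph{tower} is a sequence of spaces $Z_0\subset\dots\subset Z_n$ of the following form. The space $Z_0$ realises a block. A loop of height one in $Z_i$ is \emph{Seifert} if it is homotopic in $Z_i$ into a Seifert vertex space, and \emph{free} otherwise. The space $Z_i$ is obtained from $Z_{i-1}$ by attaching an annulus with one end on a free loop and the other on a fibre.
\end{definition}

We shall use the following consequence of Bass--Serre theory. When an annulus is attached along two loops of height one, the classes of its ends are the only free homotopy classes of height one that become identified.

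\begin{lemma}\label{l:tower}
$P$ is the fundamental group of the top of a tower.
\end{lemma}

\begin{proof}
We show that attaching an annulus along loops $a,b$ of height one turns a tower into a tower, up to homotopy equivalence.

First, any Seifert loop can be made a fibre without changing the homotopy type of $Z_0$ or the set of Seifert loops. If it is not already a fibre, write it as $w^kt_v$ with $\<w\>$ maximal cyclic. Add the flat $\<w,t_v\>$ unless a conjugate is already present, and attach to that flat a Seifert vertex $\<w\>\times\<w^kt_v\>$.

If exactly one of $a,b$ is free, we can now put the annulus at the top. If both are free and they are not homotopic, add a disjoint circle to $Z_0$ and join it first to $a$ and then to $b$. If they are free and homotopic, add a disjoint torus $\<x\>\times\<t\>$ to $Z_0$ and join its fibre to $a$.

If both are Seifert, we may take them to be fibres $t_u,t_v$, and we add the annulus to every $Z_i$. In $Z_0$ this produces a Seifert vertex $(F_u*F_v)\times\Z$, or $(F_u*\Z)\times\Z$ if $u=v$, and we still have a block. An element of the new vertex group that is elliptic in the splitting along the annulus is conjugate into an old Seifert group. By the remark preceding the lemma, the free loops of each $Z_i$ therefore remain free.
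\end{proof}

\begin{lemma}\label{l:acyl}
The splitting of $Z_i$ along its last annulus is acylindrical.
\end{lemma}

\begin{proof}
We prove this by induction, together with the following assertion: if $s$ is free in $Z_i$, then its centraliser is $\<s\>$, and no other element $s'$ of height one has $s'^k=s^k$ for some $k>0$.

The assertion for $Z_{i-1}$ shows that, at the free end of an edge of the tree for $Z_i$, the edge group meets every other edge group trivially. So segments of length three have trivial stabiliser.

Now let $s$ be free in $Z_i$, and consider its action on that tree (on the tree of the block if $i=0$). If $s$ is hyperbolic, then the stabiliser of its axis is cyclic, hence equal to $\<s\>$, and the assertion follows. If $s$ is elliptic, then $i>0$ and $s$ is free in $Z_{i-1}$. No $s^k$ fixes an edge, for by induction $s$ would then generate the edge group and be Seifert in $Z_i$. So $s^k$ fixes a unique vertex, and the assertion follows from the one for $Z_{i-1}$.
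\end{proof}

\section{The Proof of Theorem \ref{t:B}}

\begin{definition}\label{d:flat}
A \emph{flat metric} on a block consists of an inner product on $E\otimes\R$ for each flat $E$, and a homomorphism $\chi_v:F_v\times\<t_v\>\to\R$ with $\chi_v(t_v)>0$ for each Seifert vertex. We require that $(t_v|\,\cdot\,)=\chi_v$ on $E$ for each edge joining $v$ to $E$.
\end{definition}

Fix a tower for $P$. Condition (4) gives a Euclidean structure on each component of $Z_0$, and hence a flat metric. We shall use nothing else.

For each maximal cyclic $\<w\>\le F_v$, define $\lambda_w>0$ as follows. If $\<w,t_v\>$ is conjugate in the vertex group to a flat $E$, then $\lambda_w$ is the distance from $w$ to the line $\R t_v$ in $E\otimes\R$. Otherwise $\lambda_w=1$. For $g=w^kt_v^j$ put
\begin{equation}\label{e:len}
\ell(g)^2=k^2\lambda_w^2+\chi_v(g)^2/\chi_v(t_v).
\end{equation}
This agrees with the given norm on each flat, so it depends only on the free homotopy class of $g$ in $Z_0$. No annulus of the tower identifies two Seifert classes. We may therefore extend $\ell$ to a positive function on the conjugacy classes of height one in $P$.

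We prove the following by induction on $i$. The case $i=n$ gives the theorem.

\smallskip
\emph{If $A$ is the group of a component of $Z_i$ and $S\subset A$ is a finite set of elements of height one, then $A$ has a model in which every conjugate of each $s\in S$ has length $\ell(s)$.}
\smallskip

Let $i=0$. At each Seifert vertex, consider the finitely many classes $\<w\>$ that occur in flats or in elliptic elements of $S$. The Shortening Lemma, applied to a Cayley tree, gives a model $Y_v$ for $F_v$ in which their conjugates have lengths $\lambda_w$. Let $F_v\times\<t_v\>$ act on $\R$ through $\chi_v/\sqrt{\chi_v(t_v)}$. Then $Y_v\times\R$ is a model in which \eqref{e:len} gives the lengths on the subgroups concerned. For each flat we use the plane $E\otimes\R$.

If $i>0$, the inductive hypothesis gives models for the vertex groups of the last splitting. We choose them so that the conjugates of both ends of the annulus, and of the elliptic elements of $S$, have the lengths prescribed by $\ell$.

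In either case, Lemma \ref{l:sep} gives a finite-index normal subgroup $A_0\le A$ whose vertex stabilisers act on these models. Each edge stabiliser acts by the same translations on a plane or line at either end. Joining these by collars yields a piecewise flat CAT(0) tree of spaces on which $A_0$ acts geometrically, and in which the elliptic elements of $S$ have the correct lengths.

The tree is acylindrical. The $A$-conjugates of the remaining elements of $S$ have distinct axes, since each generates the stabiliser of its axis and has height one. These axes fall into finitely many $A_0$-orbits. Applying the Shortening Lemma to $A_0$ and to powers of these elements completes the induction.\qed

\part{The Combination Theorem}

Let $G$ be hyperbolic relative to a finite collection $\P$ of infinite subgroups. Following Einstein and Groves \cite{EG}, an action on a CAT(0) cube complex $X$ is \emph{relatively geometric} if it is cocompact, each $P\in\P$ fixes a point, and each infinite cube stabiliser has finite index in a conjugate of some $P$.

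To make such an action proper, we shall replace the fixed points of $P$ by a CAT(0) space $Y$ and thicken the nearby cubes by convex subsets of $Y$. There are precedents in Guirardel's core \cite{Gu} and in the cubical blow-ups of Martin and Steenbock \cite{MS}. The difficulty is that the thickening cannot be made to die out at a bounded distance, so infinitely many copies of $Y$ would contribute to each cube. We avoid this by folding $Y$ into a compact simplex, which many copies can share.

\section{Convex Systems}

A \emph{convex system} on a CAT(0) cube complex $X$ assigns a proper CAT(0) space $K_c$, the \emph{fibre}, to each cube $c$, together with compatible isometric embeddings of $K_c$ in the fibres of the faces of $c$. We require two conditions at each vertex $x$.
\begin{enumerate}
\item[(S1)] For each cube $c$ at $x$, the subset $K_c\subset K_x$ is the intersection of the $K_e$ over the edges $e$ of $c$ at $x$.
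\item[(S2)] If edges $e,f$ span a square at $x$, then the nearest-point projection $K_x\to K_e$ maps $K_f$ into $K_f$.
\end{enumerate}
A finite product of convex systems is a convex system. The \emph{total space} is obtained by gluing the products $c\times K_c$.

\begin{lemma}\label{l:link}
Suppose that each bounded subset of each $K_x$ meets only finitely many of the $K_e$. Then the total space is simply connected, locally compact and locally CAT(0).
\end{lemma}

\begin{proof}
The fibres are contractible, so the total space is homotopy equivalent to $X$. Locally it is isometric to
\[U(L)=\bigcup_{\sigma}\,[0,1]^\sigma\times K_\sigma,\]
where $\sigma$ runs over the simplices of a finite full subcomplex $L$ of the link of a vertex $x$, with $K_\emptyset=K_x$. We prove that $U(L)$ is CAT(0) by induction on the number of vertices of the flag complex $L$.

Choose a vertex $e$ and let $V$ be the union of the sets $[0,1]^\sigma\times(K_\sigma\cap K_e)$ with $\sigma$ in the link of $e$. The subsets $K_f\cap K_e$ of $K_e$ inherit (S2), so $V$ is CAT(0) by induction. So is $U(L-e)$.

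Setting the coordinates outside the link of $e$ to zero and projecting to $K_e$ defines a 1-Lipschitz retraction $U(L-e)\to V$; this uses flagness and (S2). Thus $V$ is convex in $U(L-e)$. Finally, $U(L)$ is obtained by gluing $[0,1]\times V$ to $U(L-e)$ along $V$.
\end{proof}

\section{Separating and Folding}

A hyperplane $k$ \emph{bounds} a convex subcomplex $D$ if it is dual to an edge with exactly one vertex in $D$. We write $k^+$ for the open half-space that does not contain $D$.

\begin{lemma}\label{l:cover}
Let a hyperbolic group $\G$ act geometrically on a CAT(0) cube complex, and let $D$ be a finite convex subcomplex. There is a finite-index normal subgroup $\G_1$ such that, for all $\gamma\in\G_1$ and all $k,k'$ bounding $D$:
\begin{enumerate}
\item if some cube meets both $D$ and $\gamma D$, then $\gamma=1$;
\item if $\gamma k$ is dual to an edge that meets $D$, then $\gamma k=k$;
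\item if $\gamma k$ crosses $k'$, then $k$ crosses or equals $k'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Quasiconvex subgroups of $\G$ are separable by Agol \cite{Ag} and Haglund--Wise \cite{HaW}. Hence so are their double cosets, by Minasyan \cite{Mi}. The elements that violate the three conditions form a finite union of single elements, cosets of hyperplane stabilisers and double cosets of hyperplane stabilisers. This union does not contain the identity.
\end{proof}

The next lemma is an elementary substitute for Zalgaller's theorem \cite{Za} on folding polyhedral spaces into Euclidean space.

\begin{lemma}[Folding Lemma]\label{l:fold}
Let a torsion-free group $P$ act geometrically on a piecewise flat CAT(0) space $Y_0$. Then there exist
\begin{itemize}
\item a geometric action of $P$ on a CAT(0) space $Y$;
\item a free cocompact action of $P$ on a simplicial complex $\Theta$;
\item continuous equivariant maps $Y\to\Theta$ and $\iota:\Theta\to Y$;
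\item a $P$-invariant map $\psi$ from $\Theta$ to a Euclidean simplex $Q$,
\end{itemize}
such that on each simplex of $\Theta$ the maps $\iota$ and $\psi$ are injective, their images are convex, and $\psi\iota^{-1}$ is an isometry.
\end{lemma}

\begin{proof}
Consider the nerve of the covering of $Y_0$ by its flat convex pieces. Small open neighbourhoods of the pieces have the same nerve, so a partition of unity maps $Y_0$ to it equivariantly.

Send the barycentre of each simplex of the nerve, equivariantly, to a point of the corresponding intersection. The vertices of a simplex of the barycentric subdivision then land in a single piece, so we can extend affinely to a map $\iota_0$. Let $\Theta$ be a further subdivision for which $\Theta/P$ is a simplicial complex.

Embed $\Theta/P$ in the regular simplex $\Delta$ of side $\lambda$ on the same vertex set. Put $Y=Y_0\times\Delta$ and let $\iota$ be the product map. It is affine and injective on each simplex.

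Assign length $(\lambda^2+d^2)^{1/2}$ to each edge of $\Theta/P$, where $d$ is the length of its image under $\iota_0$. Assign length $\lambda$ to the other edges of $\Delta$. For large $\lambda$ these lengths are nearly equal, so they are the edge lengths of a Euclidean simplex $Q$. Let $\psi$ be the simplicial map $\Theta\to Q$.
\end{proof}

\section{The Proof of the Combination Theorem}

\subsection{Filling}\label{s:fill}
A \emph{filling} of $G$ is a quotient $\G=G/K$, where $K$ is normally generated by subgroups $N_P\lhd P$. A statement holds for \emph{long} fillings if it holds whenever the $N_P$ avoid some finite set of non-trivial elements. For long fillings, $K\cap P=N_P$, the kernel $K$ avoids any prescribed finite set of non-trivial elements, and $\G$ is hyperbolic relative to the groups $P/N_P$ \cite{Os,GM1}.

Let $X_P\subset X$ be the union of the cubes whose stabilisers have finite index in $P$. It is finite, since the action is cocompact and $P$ is malnormal. Distinct translates of these subcomplexes are disjoint. Choose each $N_P$ of finite index, acting trivially on $X_P$. Then $X_P$ is the fixed set of $N_P$, so it is convex.

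For long fillings of this kind, $\bar X=X/K$ is a CAT(0) cube complex \cite[Corollary 6.6]{GM2}, on which the hyperbolic group $\G$ acts geometrically. Such fillings exist by residual finiteness. Fix one, and write $\pi:X\to\bar X$. The image $\bar X_P$ of $X_P$ is locally convex, hence convex.

Until Subsection \ref{s:total} we fix $P$. Write $N=N_P$ and $\bar P=P/N$, and take $Y,\Theta,Q,\iota,\psi$ from the Folding Lemma.

Near $X_P$, the map $X\ssm X_P\to\bar X\ssm\bar X_P$ is a covering with group $N$. Nearest-point geodesics retract $\bar X\ssm\bar X_P$ equivariantly into a small punctured neighbourhood of $\bar X_P$. Pulling back, we extend our covering to an $N$-covering
\[U\to\bar X\ssm\bar X_P\]
with an action of $P$. The preimage of a convex set is a disjoint union of copies of it, which we call its \emph{sheets}. The stabiliser of a sheet in $P$ meets $N$ trivially, so it is trivial.

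\subsection{Labelling distant hyperplanes}
Choose $o\in\bar X_P$ fixed by $\bar P$, and a metric sphere $\Sigma$ about $o$ that encloses $\bar X_P$. Let $\tilde\Sigma$ be its preimage in $U$. Since $Y$ is contractible, there is a continuous equivariant map $\tilde\Sigma\to Y\to\Theta$. Composing with the lift of radial projection gives an equivariant map $f$ to $\Theta$, defined on the part of $U$ outside $\tilde\Sigma$.

Let $D$ be the cubical convex hull of a large ball about $o$. For $k$ bounding $D$, let $\hat k$ be the union of $k^+$ with the carrier of $k$. This convex set is far from $o$. Since $\bar X$ is hyperbolic and CAT(0), the diameter of its radial projection to $\Sigma$ tends to zero, uniformly in $k$, as the ball grows.

We may therefore assume that $f$ maps each sheet $\tilde k$ of each $\hat k$ into the open star, in the barycentric subdivision of $\Theta$, of the barycentre of some simplex $\tau(\tilde k)$. Choose these simplices equivariantly. Two such stars meet only if one simplex is a face of the other, so
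\begin{equation}\label{e:nest}
\tilde k\cap\tilde k'\neq\emptyset\quad\Longrightarrow\quad \tau(\tilde k)\text{ and }\tau(\tilde k')\text{ are nested.}
\end{equation}

Label $k$ by the face $\psi(\tau(\tilde k))$ of $Q$, which does not depend on the sheet. Take $\G_1$ from Lemma \ref{l:cover}, and give each $\G_1$-translate of $k$ the same label. By that lemma and \eqref{e:nest}, labels are well defined, crossing hyperplanes have nested labels, and the only labelled hyperplanes dual to edges meeting $D$ are those that bound $D$.

\subsection{The system associated to $P$}
For each hyperplane $h$ that crosses $D$ but not $\bar X_P$, let $h^+$ be the open half-space that misses $\bar X_P$. Choose, equivariantly, a point $p(\tilde h)\in Y$ for each sheet $\tilde h$ of $h^+$.

The vertices $\tilde x\in U$ over $D$ lie in finitely many $P$-orbits. So there is a number $R$ such that, for each $\tilde x$, the points $p(\tilde h)$ and sets $\iota(\tau(\tilde k))$ of all sheets containing $\tilde x$ lie within $R$ of one another. Using closed balls in $Y$, define
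\[K(\tilde x)=\bigcap_{\tilde h\ni\tilde x}B\big(p(\tilde h),R\big).\]
This compact convex set contains all of those points and sets.

We assign a fibre to each cube $c$ of $X$ as follows.
\begin{enumerate}
\item If $\pi(c)$ is crossed by labelled hyperplanes, then $K_c$ is the smallest of their labels.
\item If $\pi(c)$ is crossed by no labelled hyperplane and misses $\G_1D$, then $K_c=Q$.
\item If $\pi(c)\subset D$ but $\pi(c)\not\subset\bar X_P$, lift $\pi(c)\ssm\bar X_P$ to $U$. Let $K_c$ be the intersection of the sets $K(\tilde x)$ over the vertices of the lift. The results for different lifts are identified by $N$.
\item If $c\subset X_P$, then $K_c=Y$.
\end{enumerate}

The embeddings into fibres of faces are inclusions, with two provisos. A cube of type (3) that meets $X_P$ has a preferred lift, because $U$ agrees with $X$ near $X_P$; we use this lift to embed $K_c$ in $Y$. If a cube of type (1) has a face of type (3), then its smallest label is $\psi(\tau(\tilde k))$ for a sheet $\tilde k$ containing the chosen lift of that face. We embed this label as $\iota(\tau(\tilde k))$, by means of $\iota\psi^{-1}$. This is compatible with the other inclusions by \eqref{e:nest}.

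Let $G_P$ be the preimage of $\G_1\bar P$ in $G$, acting trivially on $Q$. Every remaining cube is a $G_P$-translate of one of type (3) or (4), and we extend the definition equivariantly. This is consistent because all of our choices were $P$-equivariant.

Condition (S1) holds by construction and the choice of $R$. We check (S2) at a vertex $x$. If $\pi(x)\notin\G_1D$, then the fibres of two edges spanning a square are nested, and there is nothing to prove.

Suppose that $\pi(x)\in D$. Each $K_e$ is either $K_x$, or a set $K_x\cap B(p,R)$ with $p\in K_x$, or a simplex $\iota(\tau)$. If $e,f$ span a square, then $K_e$ and $K_f$ are nested unless both are of the second kind. In that case the centre $p$ for $e$ lies in $K_f$, by the choice of $R$. Projection to $K_e$ moves each point along the geodesic towards $p$, so it preserves the convex set $K_f$.

We have thus constructed a $G_P$-invariant convex system. Its fibre is $Y$ over $G_PX_P$ and is compact elsewhere.

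\subsection{The total space}\label{s:total}
Take the product, over all $P\in\P$ and all cosets in the finite set $G/G_P$, of the translates of these systems. The result is $G$-invariant.

A cube with trivial stabiliser has compact fibre. A cube of $X_P$ has fibre $Y\times(\text{compact})$, on which its stabiliser acts geometrically. At a vertex of $X_P$, the edges leaving $X_P$ have compact fibres and fall into finitely many orbits under the stabiliser of the vertex. Hence the hypothesis of Lemma \ref{l:link} holds, and $G$ acts properly and cocompactly on the total space. That space is therefore complete, and so it is CAT(0).\qed

\part{The General Case}

To apply the Combination Theorem, we must cubulate $F\rtimes_\phi\Z$ relative to its polynomial pieces. Dahmani and Krishna \cite{DK} constructed relative cubulations for automorphisms that are fully irreducible and atoroidal relative to a free factor system. For an arbitrary automorphism we shall lift walls from a hyperbolic filling.

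\section{Cubulated Fillings}

Let $G=F\rtimes_\phi\Z$. The non-trivial maximal polynomially growing subgroups of $F$ are finitely generated, and they form a malnormal family with finitely many conjugacy classes \cite{Le}. The group $G$ is hyperbolic relative to their mapping tori $P_i=A_i\rtimes\Z$ \cite{Gh,DL}. The $P_i$ are one-ended and residually finite.

\begin{lemma}\label{l:filling}
$G$ has arbitrarily long fillings, along finite-index subgroups of the $P_i$, that are hyperbolic and act geometrically on CAT(0) cube complexes.
\end{lemma}

\begin{proof}
First fill along deep characteristic finite-index subgroups $A_i'\le A_i$. The quotient $G'$ is hyperbolic relative to virtually cyclic groups, hence hyperbolic. It has the form $F'\rtimes\Z$. Here $F'$ is a long filling of $F$ along finite-index subgroups of a malnormal quasiconvex family, so $F'$ is hyperbolic too.

Dahmani, Krishna and Mutanguha \cite{DKM} proved that if both $F'$ and $F'\rtimes\Z$ are hyperbolic, then the latter is cocompactly cubulated. So $G'$ is virtually special \cite{Ag}.

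By Wise's Malnormal Special Quotient Theorem \cite{Wi2,AGM2}, the groups $P_i/A_i'$ have finite-index subgroups such that every filling of $G'$ along finite-index normal subgroups inside these is hyperbolic and virtually special. Such a quotient is cocompactly cubulated \cite[Lemma 7.14]{Wi2}. Both fillings can be made as long as we like.
\end{proof}

\section{Lifting Walls}

We use the following criterion of Einstein and Groves \cite[Theorem 2.6]{EG}, which builds on work of Bergeron and Wise \cite{BW}. Let $(G,\P)$ be relatively hyperbolic with one-ended peripheral subgroups. Suppose that any two points of the Bowditch boundary lie in $H$-distinct components of the complement of the limit set of some full, relatively quasiconvex, codimension-one subgroup $H$. Then $G$ acts relatively geometrically on a CAT(0) cube complex. (\emph{Full} means that $H$ meets each peripheral conjugate in a finite or finite-index subgroup.)

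\begin{proposition}\label{p:lift}
Let $(G,\P)$ be torsion-free and relatively hyperbolic, with one-ended peripheral subgroups. If $G$ satisfies the conclusion of Lemma \ref{l:filling}, then it acts relatively geometrically on a CAT(0) cube complex.
\end{proposition}

\begin{proof}
Let $\C$ be the cusped graph of \cite{GM1}. There is an integer $\delta\ge1$ such that $\C$ and its quotients $\bar\C=\C/K$ by long fillings are all $\delta$-hyperbolic \cite[Proposition 2.3]{AGM1}. We take $\delta$ to serve for both slim triangles and the four-point condition. The part of a horoball of depth at least $R$ is convex when $R>2\delta$; we call it an \emph{$R$-horoball}.

Put $q=100\delta$. Fix $L$ and $q'$ such that every $L$-local $(1,4q)$-quasigeodesic is at Hausdorff distance at most $q'$ from any geodesic with the same endpoints. Put $\ell=q+q'+30\delta$ and $R=2\ell$.

Fix a cubulated filling $\G=G/K$ so long that
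\begin{equation}\label{e:long}
d(u,ku)>2L+4q+4\ell\quad\text{whenever $1\ne k\in K$ and $u$ has depth at most $R+q+2L$.}
\end{equation}
This is possible because only finitely many conjugacy classes need be avoided.

Let $\xi\ne\xi'$ be boundary points. Choose a geodesic joining them, a vertex $z$ of depth zero on it, and the two vertices $x,y$ at distance $\ell$ from $z$ along it. By \eqref{e:long}, $[x,y]$ maps to a geodesic $[\bar x,\bar y]$. All Gromov products below are based at $\bar z$.

\smallskip
\noindent\emph{Step 1: a periodic bisector in $\bar\C$.} Choose $R_1>R+q$ so that each horoball level of depth $R_1$ in $\bar\C$ is a complete graph. Let $V$ be the set of vertices of depth at most $R_1$; it spans a convex subgraph on which $\G$ acts geometrically. Let $j$ be an equivariant map from $V$ to the vertices of the cube complex for $\G$. It is a quasi-isometry, with $\rho$-dense image say. Put
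\[A=\{u\in V: d(u,\bar x)<d(u,\bar y)\}.\]
Then $(u\cdot\bar y)\le\delta$ for $u\in A$, and $(u\cdot\bar x)\le\delta$ for $u\notin A$.

Let $D$ be the convex hull of a large ball containing $j[\bar x,\bar y]$. For $k$ bounding $D$, let $V_k$ be the preimage of the closed $\rho$-neighbourhood of $k^+$. Label $k$ by $1$ if $V_k\subset A$, and by $0$ if $V_k\cap A=\emptyset$; otherwise leave it unlabelled. Crossing labelled hyperplanes have the same label.

If the ball is large, any two points of $V_k$ have Gromov product greater than $2\delta$. When $k$ is unlabelled, $V_k$ meets both $A$ and its complement, so the four-point condition gives
\[(u\cdot\bar x),\ (u\cdot\bar y)\le2\delta\qquad(u\in V_k).\]

Extend the labels over the subgroup $\G_1$ of Lemma \ref{l:cover}. Let $C\supset D$ be the convex subcomplex spanned by the vertices that no labelled hyperplane separates from $D$. Its stabiliser $\bar H$ in $\G_1$ acts cocompactly on it, and so is quasiconvex.

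Each vertex outside $C$ lies beyond a labelled hyperplane that bounds $C$. If it lies beyond two, then they cross and have the same label. So these vertices inherit labels, which agree on adjacent vertices outside $C$.

Let $A'$ consist of the $u\in V$ such that either $j(u)$ has label $1$, or $u\in h(A\cap j^{-1}D)$ for some $h\in\bar H$. This set is $\bar H$-invariant. The edges leaving it map close to $C$, so they lie in finitely many $\bar H$-orbits. Moreover $A'$ agrees with $A$ outside the sets $V_k$ with $k$ unlabelled.

Extend $A'$ to $\bar\C$ by making it constant along vertical rays below depth $R_1$. Let $\Sigma$ be the set of endpoints of edges leaving $A'$. We have $\bar x\in A'$, $\bar y\notin A'$ and
\begin{equation}\label{e:mid}
(u\cdot\bar x),\ (u\cdot\bar y)\le5\delta\qquad(u\in\Sigma).
\end{equation}

\smallskip
\noindent\emph{Step 2: lifting its hull.} Take the union of all geodesics between points of $\Sigma$, and add every $R$-horoball that this union meets. The result is $10\delta$-quasiconvex. Let $\bar W$ be its $q$-neighbourhood. It has the following properties.
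\begin{itemize}
\item Two vertices of $\bar W$ at distance $d$ are joined in $\bar W$ by a path of length at most $d+4q$.
\item If $\bar W$ reaches depth $R+q$ in a horoball, then it contains the $R$-horoball.
\item $\bar H$ acts cofinitely on $\bar W\cap V$.
\item By \eqref{e:mid}, $\bar W$ contains the ball of radius $10\delta$ about $\bar z$, and is at distance at least $q'+16\delta$ from $\bar x$ and $\bar y$.
\end{itemize}

Let $W$ be the component containing $z$ of the preimage of $\bar W$. We claim that $W$ is $q'$-quasiconvex. It suffices to show that vertices $u,u'$ at distance at most $L$ in $W$ are joined in $W$ by a path of length at most $d(u,u')+4q$.

If $u$ has depth at least $R+q+L$, then a geodesic from $u$ to $u'$ stays in an $R$-horoball contained in $W$. Otherwise, lift a short path in $\bar W$ from the image of $u$ to the image of $u'$. The lift ends at some $ku'$ with $d(u',ku')\le2L+4q$, and $k=1$ by \eqref{e:long}. This proves the claim.

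Since $W$ is quasiconvex, contains $z$ and is far from $x$ and $y$, it misses the rays from $x$ and $y$ to $\xi$ and $\xi'$. For the same reason, neither $\xi$ nor $\xi'$ is a limit point of $W$.

Let $H$ be the stabiliser of $W$ in the preimage of $\bar H$. It acts cofinitely on each part of $W$ of bounded depth. Also $W$ contains every $R$-horoball that it enters deeply, and $H$ then contains the filling subgroup of that horoball. Hence $H$ is relatively quasiconvex and full, and its limit set is that of $W$.

\smallskip
\noindent\emph{Step 3: the wall.} Let $\omega$ be the set of edges of $W$ whose images leave $A'$. A loop of length at most $16\delta$ that meets $\omega$ lies in $W$, so it crosses $\omega$ an even number of times. Such loops normally generate $\pi_1\C$. Therefore $\omega$ divides the vertices of $\C$ into two sides. Passing to a subgroup of index at most two, we may assume that $H$ preserves each side.

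The segment $[\bar x,\bar y]$ passes between $A'$ and its complement an odd number of times, and by \eqref{e:mid} it does so only within $5\delta$ of $\bar z$. So $[x,y]$ crosses $\omega$ an odd number of times.

Every boundary point outside the limit set of $H$ has a neighbourhood lying on one side. The complement of the limit set is thus partitioned into two $H$-invariant open sets, one containing $\xi$ and the other $\xi'$. The two sides meet $G$ in $H$-invariant sets with $H$-cofinite edge boundary. Neither is $H$-cofinite, because $G$ accumulates at $\xi$ and $\xi'$. So $H$ has codimension one, and the criterion applies.
\end{proof}

\section{The Proof of the Main Theorem}

$(1)\Rightarrow(2)$. Induce the action of a finite-index normal CAT(0) subgroup to an action of $G$ on a finite product. This action is proper. Every element has a semisimple power, and so is semisimple \cite[II.6.7, II.6.8]{BH}.

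$(2)\Rightarrow(3)$. By the Flat Torus Theorem \cite[II.7.1]{BH}, commuting elements act by translations on a common flat. Let $(g|h)$ be the inner product of their translation vectors. For $g\ne1$, the centraliser of $g$ preserves the splitting $\mathrm{Min}(g)=Y\times\R$ and acts on the second factor by translations \cite[II.6.8]{BH}. The number $(g|h)$ is the translation length of $g$ times the translation of $h$ on that factor. So it is independent of the flat and is a homomorphism in $h$.

$(3)\Rightarrow(4)$. Euclidean structures restrict to subgroups.

$(4)\Rightarrow(1)$. If $\phi$ grows polynomially, this is Theorem \ref{t:B}. If there are no polynomial pieces, then $G$ is hyperbolic and \cite{HW} applies.

Otherwise, Lemma \ref{l:filling} and Proposition \ref{p:lift} give a relatively geometric action of $G$ on a CAT(0) cube complex. Theorem \ref{t:B} gives a model for each polynomial piece $P_i$. By Lemma \ref{l:sep}, there is a finite-index normal subgroup $G_0\le G$ such that each $G_0\cap P_i$ acts in that model.

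The group $G_0$ is hyperbolic relative to finitely many conjugates of the groups $G_0\cap P_i$, and its action on the cube complex is relatively geometric. By the Combination Theorem, $G_0$ is CAT(0).\qed

\smallskip
This argument uses (4) only inside the polynomial pieces, and (3) passes to subgroups. Corollary \ref{c:A} follows.

\end{document}
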